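# UNDECIDABLE PROBLEMS ABOUT SURGERY CURVES IN 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be the circle bundle over the torus with Euler number one. We show that there is an integer $k$ for which no algorithm can decide whether a closed triangulated 3-manifold is obtained from $N$ by Dehn surgery along a link of at most $k$ unknots. The same examples show that the existence of a degree one map between closed 3-manifolds is undecidable. There is a similar theorem for null-homologous surgery curves, in which the ambient manifold may be hyperbolic. We also prove an undecidability theorem for unknotting operations in the 3-sphere: one cannot compute how many times distinct components of a link must pass through each other in order to unlink it.

## 1. INTRODUCTION

Suppose that we wish to pull apart an oriented link $L$ in $S^3$. Each component may pass through itself free of charge, but we pay whenever two different components cross. Can the least possible cost be calculated?

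It is convenient to allow more general moves. A *crossing circle* is the boundary of an embedded disc that meets $L$ transversely in two points of opposite sign. Surgery on it with slope $\pm1/q$ is a *crossing change of order $q$*. Let $h_q(L)\in\mathbb N\cup\{\infty\}$ be the least number of such moves between distinct components that will unlink $L$, when ordinary crossing changes of a component with itself are allowed and are not counted.

**Theorem 1.1.** *There are integers $n$ and $k$ such that, for each $q\geq1$, no algorithm decides whether a given $n$-component link $L$ has $h_q(L)\le k$. In particular, $h_1$ is not computable.*

The invariant $h_1$ is the homotopy trivialising number of Davis, Orson and Park [6], who calculated it for three-component links. Bosman, Davis, Martin, Otto and Vance [3] treated four components. They also showed that the linking numbers determine $h_1$ up to an error depending only on $n$. Link homotopy itself is decidable, by work of Habegger and Lin [10]. Earlier negative results on unlinking operations established NP-hardness [7, 12].

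Our other theorems concern surgery curves in general 3-manifolds. Lackenby [14] showed that, under a homological hypothesis, a given 3-manifold contains only finitely many knots that have irreducible atoroidal exterior and admit an exceptional surgery at distance greater than one. He found them all by inserting tangles from a fixed list into a triangulation. As an application, for a non-satellite knot and $|q|>1$, he found all the $1/q$ surgeries along unknotted, null-homologous curves that lower its genus.

One would like to extend this kind of algorithm from one surgery curve to several. Since the homeomorphism problem is soluble [13], it would be enough to confine the curves to a computable finite list. We show that this is impossible, both for unknotted curves and for null-homologous ones.

**Definition 1.2.** A *link of unknots* in a 3-manifold is a link in which each component bounds an embedded disc. The disc may meet the other components. The *Heisenberg manifold* is the oriented circle bundle over the torus with Euler number one.

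**Theorem 1.3.** *There is an integer $k$ such that no algorithm decides whether a given closed triangulated 3-manifold is obtained from the Heisenberg manifold by Dehn surgery along a link of at most $k$ unknots.*

Surgery along unknots is closely related to degree one maps, by work of Boileau and Wang [2] and Gadgil [9]. Our examples therefore settle another decision problem.

**Theorem 1.4.** *No algorithm decides whether a given closed oriented triangulated 3-manifold admits a degree one map to the Heisenberg manifold.*

The next theorem shows that nilpotent fundamental groups are not essential. Let $\Sigma_g$ be the closed orientable surface of genus $g$.

**Theorem 1.5.** *There is an integer $g$ with the following property. Let $N$ be any closed oriented 3-manifold with the integral cohomology ring of $\Sigma_g\times S^1$. Then there is an integer $k$ such that no algorithm decides whether a given closed triangulated 3-manifold is obtained from $N$ by Dehn surgery along a link with at most $k$ components, each null-homologous.*

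By a theorem of Myers [17], we may take $N$ to be hyperbolic. Theorems 1.3 and 1.5 hold whether or not the slopes are required to be integral. They also hold for every larger $k$, and with no bound at all.

**Corollary 1.6.** *In the setting of Theorem 1.3 or 1.5, no algorithm takes a triangulation of $M$ and returns a finite list of framed links in $M$ with the following property: if $M$ has an integral surgery description of the stated kind, then the list contains the dual link of one such description.*

All the proofs start from Hilbert's tenth problem. The main difficulty is that a solution can be uncomputably large, whereas the number of moves must be fixed in advance. We overcome this in three different ways, in Lemma 3.3, Proposition 7.1 and Lemma 8.1.

We do not settle the computability of the ordinary unknotting number, or of the Dehn surgery number over $S^3$. Section 9 discusses the role of our hypotheses.

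## 2. THREE FORMS OF HILBERT'S TENTH PROBLEM

By the theorem of Davis, Putnam, Robinson and Matiyasevich [15], there is an integer polynomial, depending on a parameter $c\in\mathbb N$, such that the set $\mathcal D$ of parameters for which it has an integer zero is not recursive. Name each intermediate value in the evaluation of this polynomial. This gives a system $\mathcal E_c$ of equations of the forms
$$x=\text{constant},\qquad x+y=z,\qquad xy+z=0,$$
which is soluble in $\mathbb Z$ exactly when $c\in\mathcal D$. Only the constants depend on $c$, and no unknown occurs in two equations of the first form. Every object below that carries a subscript $c$ is constructed from $c$ by an algorithm.

We need three reformulations, all of familiar type. For the first, compare the matrix completion problems of [20]. The second is the usual way to encode arithmetic in nilpotent groups [8, 18]. For the third, compare [4].

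**Lemma 2.1.** *There is a finite bipartite graph, independent of $c$ and with vertex classes $\mathcal A$ and $\mathcal B$, with the following property. From $c$ one can compute an integer $\sigma_i$ for each vertex $i$, and an integer $\gamma_{ab}$ for each edge $ab$, such that $c\in\mathcal D$ if and only if there are vectors $v_i\in\mathbb Z^5$ satisfying*
$$\sum_{s=1}^5v_i(s)=\sigma_i\ \text{ for each vertex } i,\qquad v_a\cdot v_b=\gamma_{ab}\ \text{ for each edge } ab.\tag{$*$}$$

*Proof.* We describe the unknown vectors and the conditions on them. Each prescribed scalar product is an edge of the graph.

Start with $e_1,\dots,e_4$ in class $\mathcal A$ and $f_1,\dots,f_4$ in class $\mathcal B$, and require that $e_i\cdot f_j=\delta_{ij}$. Each $f_j$ is to have coordinate sum $1$. All other vectors are to have coordinate sum $0$. For each further vector $u$ in class $\mathcal A$, require that $u\cdot f_4=0$.

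The $e_i$ then form a rational basis for the vectors with sum zero. So, for these further vectors $u$, and any $v$ in class $\mathcal B$,
$$u\cdot v=\sum_{i=1}^3(u\cdot f_i)(e_i\cdot v).$$
We represent $u$ by the triple $(u\cdot f_i)_{i\le3}$, and $v$ by the triple $(e_i\cdot v)_{i\le3}$. We are free to prescribe entries of these triples, and scalar products between triples of opposite classes.

Conversely, any integer triples can be realised. Take $f_i$ to be the $i$th standard basis vector, and $e_i$ to be $f_i$ minus the fifth. Take
$$u=(u_1,u_2,u_3,0,-\textstyle\sum u_i),\qquad v=(v_1,v_2,v_3,-\sum v_i,0).$$

For each unknown $x$ of $\mathcal E_c$, introduce the following triples in class $\mathcal A$, where a star marks an entry that is not prescribed:
$$P_x=(1,*,0),\quad Q_x=(1,0,*),\quad R_x=(1,1,*),\quad S_x=(0,1,*).$$
In class $\mathcal B$, introduce $(*,1,1)$ orthogonal to $P_x$ and $Q_x$, then $(*,0,1)$ orthogonal to $Q_x$ and $R_x$, and then $(0,*,1)$ orthogonal to $R_x$ and $S_x$. These exist exactly when the four starred entries in the display are equal. Call their common value $x$.

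Now $x+y=z$ holds exactly when some triple $(*,*,1)$ is orthogonal to $Q_x$, $S_y$ and $R_z$. Similarly, $xy+z=0$ holds exactly when some triple $(*,*,1)$ is orthogonal to $Q_z$, $S_y$ and $P_x$. Add one such triple for each of these equations. Impose the constant equations by prescribing the starred entry of $P_x$. $\square$

**Lemma 2.2.** *There are integers $r$ and $s$, independent of $c$, with the following property. From $c$ one can compute integers $m_{jil}$ such that the functions*
$$\omega_j(v_1,\dots,v_r)=\sum_{i<l}m_{jil}\det(v_i,v_l)\qquad(1\le j\le s)$$
*on $(\mathbb Z^2)^r$ satisfy:*

*(i) if $c\in\mathcal D$, they have a common zero with $v_1=(1,0)$ and $v_2=(0,1)$;*

*(ii) if they have a common zero with $\det(v_1,v_2)=\pm1$, then $c\in\mathcal D$.*

*Proof.* Besides $v_1$ and $v_2$, take two vectors $p_x$ and $p'_x$ for each unknown $x$. Impose
$$\det(v_1,p_x)=0,\qquad\det(p'_x,v_2)=0,\qquad\det(p_x,v_2)=\det(v_1,p'_x).$$
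In each equation of $\mathcal E_c$, replace a linear term $x$ by $\det(p_x,v_2)$, a product $xy$ by $\det(p_x,p'_y)$, and a constant $m$ by $m\det(v_1,v_2)$.

The resulting equations are preserved by $GL_2(\mathbb Z)$. So, if $\det(v_1,v_2)=\pm1$, we may assume that $v_1,v_2$ is the standard basis. The equations then say that $p_x=(x,0)$ and $p'_x=(0,x)$, where the integers $x$ solve $\mathcal E_c$. $\square$

**Lemma 2.3.** *There are integers $d$ and $e$, independent of $c$, and a $d\times d$ matrix $A_c(y)$ of integral linear forms in $y\in\mathbb Z^e$, such that $c\in\mathcal D$ if and only if $\det A_c(y)=\pm1$ for some $y$.*

*Proof.* Write each equation of $\mathcal E_c$ as $l_1l_2+l_3=0$, where the $l_i$ are affine functions. Make them linear, using a new variable $y_0$. Let $A_c(y)$ be block diagonal, with one block $(y_0)$ and, for each equation, a block
$$\begin{pmatrix}y_0&l_1\\-3l_2&y_0+3l_3\end{pmatrix}.$$
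If the determinant is $\pm1$, then after changing the sign of $y$ if necessary, $y_0=1$. The displayed block then has determinant $1+3(l_1l_2+l_3)$. This is $\pm1$ exactly when the equation holds. $\square$

## 3. THE LINK HOMOTOPY BACKGROUND

Let $I$ be a set of $n$ labels. Let $\mathcal H$ be the set of string links with strands labelled by $I$, up to *homotopy*, meaning isotopy and crossing changes of a strand with itself. For $S\subset I$, the *reduced free group* $RF(S)$ has generators $x_i$ for $i\in S$, and relations saying that each generator commutes with all its conjugates. It is nilpotent. We use the following facts from [16] and [10, Sections 1 and 2].

**Theorem 3.1.** *(i) The set $\mathcal H$ is a group under stacking. When $n=2$, linking number identifies it with $\mathbb Z$. A string link is trivial in $\mathcal H$ if and only if its closure is homotopic to the unlink.*

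*(ii) The kernel $R_j\subset\mathcal H$ of the deletion of strand $j$ is isomorphic to $RF(I-\{j\})$. A word corresponds to the pure braid in which strand $j$ traces out that word around the other strands.*

*(iii) For $j\notin S$, the class of strand $j$ in the exterior of the strands in $S$ defines an element $\lambda^j_S(T)\in RF(S)$. This depends only on the homotopy class of the part of $T$ labelled by $S\cup\{j\}$. It is compatible with the projections $RF(S)\to RF(S')$. For $T\in R_j$, it is the image of $T$.*

Write $x_{ij}$ for the generator $x_i$ of $R_j$, with conventions chosen so that its linking number is $1$. Put $Z_{ij}=R_i\cap R_j$. This is a normal subgroup of $\mathcal H$. It is also the normal closure of $x_i$ in $R_j$, and hence is abelian. We sometimes write it additively, as a module over $\mathbb Z[R_j]$ with the conjugation action. Let $X_l$ be the operator $x_l-1$.

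**Lemma 3.2.** *A product of the operators $X_l$ acts as zero on $Z_{ij}$ if it contains $X_i$ or has a repeated index. Hence $x_l^t$ acts as $1+tX_l$ for every integer $t$. Also, $Z_{ij}$ is spanned by the elements $Yx_{ij}$, where $Y$ is a monomial with distinct indices in $I-\{i,j\}$.*

*Proof.* The normal closure of $x_l$ in $R_j$ is abelian. Its intersection with $Z_{ij}$ is therefore a submodule that is killed by $X_l$. This submodule contains the image of $X_l$, and is the whole module when $l=i$. This proves the first assertion, and the others follow. $\square$

The next lemma says that a large linking number can absorb an arbitrary error at no extra cost. It is close in spirit to the upper bounds in [3].

**Lemma 3.3.** *Let $m=2^nn!$. Every element of $Z_{ij}$ in which strands $i$ and $j$ have linking number $m$ is a product of exactly $m$ conjugates of $x_{ij}$ by elements of $R_j$.*

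*Proof.* We claim that, for a monomial $Y$ of length $d\geq1$ and any integer $t$, the operator $(2^d-1)+tY$ is a sum of $2^d-1$ group elements. For $d=1$, use $x_l^t$. If the claim holds for $P_\pm=(2^d-1)\pm tY$, then it holds for
$$x_lP_++P_-+x_l^{-(2^d-1)}=(2^{d+1}-1)+tX_lY.$$
This proves the claim.

By Lemma 3.2, the given element is $(m+\sum_Yt_YY)x_{ij}$. The sum is over at most $n!$ non-empty monomials, each of length less than $n$. Apply the claim to each of them. This uses at most $m$ group elements, and we make up the difference with copies of the identity. $\square$

**Lemma 3.4.** *(i) Suppose that a crossing change of order $q$ between strands $i$ and $j$ changes their linking number by $\epsilon q$, where $\epsilon=\pm1$. If $i\in S$ and $j\notin S$, then it multiplies $\lambda^j_S$ by a conjugate of $x_i^{\epsilon q}$.*

*(ii) For any string link $T$, any $g\in R_j$ and either sign $\epsilon$, some crossing change of order $q$ turns $T$ into a string link homotopic to $Tgx_{ij}^{\epsilon q}g^{-1}$.*

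*Proof.* For (i), perform the move by keeping strand $i$ still and winding strand $j$ around it $q$ times. This inserts the $q$th power of a meridian of strand $i$, or its inverse, into the path traced by strand $j$.

For (ii), represent $g$ by a pure braid, and isotope $T$ to $T\cdot g\cdot1\cdot g^{-1}$. In the trivial factor, consider the sub-cylinder that supports $x_{ij}$ and contains only strands $i$ and $j$. Inside it, make a crossing change of order $q$ that gives these strands linking number $\epsilon q$. By Theorem 3.1(i), the result is homotopic to $x_{ij}^{\epsilon q}$ within the sub-cylinder. $\square$

## 4. PROOF OF THEOREM 1.1

Take the graph of Lemma 2.1, and let $I=\mathcal A\cup\mathcal B\cup\{0,\infty\}$. Put $n=|I|$ and $m=2^nn!$. Call a pair of vertices *heavy* if it is not an edge. Since the graph is bipartite, any three vertices include a heavy pair. Define
$$w=\Big(5+\sum_{i\in\mathcal A\cup\mathcal B}\sigma_iX_i+\sum_{ab}\gamma_{ab}X_aX_b\Big)x_{0\infty}\in Z_{0\infty},$$
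where the last sum is over the edges, with $a\in\mathcal A$. Let $L_c$ be the closure of a pure braid representing
$$T=w^q\prod_{e\text{ heavy}}x_e^{qm}.$$
Let $k$ be $5$ plus $m$ times the number of heavy pairs. Neither $n$ nor $k$ depends on $c$ or $q$. So Theorem 1.1 follows from the next result.

**Proposition 4.1.** *We have $h_q(L_c)\le k$ if and only if $c\in\mathcal D$.*

*Proof.* Suppose first that $c\in\mathcal D$, and take vectors satisfying $(*)$. For $1\le s\le5$, put
$$g_s=\prod_{a\in\mathcal A}x_a^{v_a(s)}\prod_{b\in\mathcal B}x_b^{v_b(s)}\in R_\infty,$$
and let $w'=\sum_sg_sx_{0\infty}$.

Expand $w'$ using Lemma 3.2. By $(*)$, every monomial that survives in $w-w'$ contains both members of some heavy pair $e$. The corresponding term becomes trivial when either strand of $e$ is deleted, and so lies in $Z_e$. Thus, in multiplicative notation,
$$w=w'\prod_eu_e,\qquad u_e\in Z_{0\infty}\cap Z_e.$$
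The two strands of $e$ have linking number zero in $u_e$, because $u_e\in R_\infty$. All the groups $Z_{ij}$ are abelian and normal. Hence there are conjugates $u'_e$ of $u_e$ such that
$$T=(w')^q\prod_e(u'_ex_e^m)^q.$$
The first factor is a product of five conjugates of $x_{0\infty}^q$. By Lemma 3.3, the factor indexed by $e$ is a product of $m$ conjugates of $x_e^q$. Lemma 3.4(ii) removes these $k$ conjugates one at a time. So $h_q(L_c)\le k$.

Conversely, suppose that $L_c$ can be unlinked with at most $k$ counted moves. Components $0$ and $\infty$ have linking number $5q$, and each heavy pair has linking number $mq$. A counted move changes one linking number by $\pm q$. So there are exactly five moves between $0$ and $\infty$, each lowering their linking number. All the other counted moves are between heavy pairs.

We may regard all the moves as moves on string links. Indeed, let $D$ be the disc along which the link is cut open. A crossing disc can be shrunk towards an arc with endpoints on the link, and the intersections of this arc with $D$ can be pushed off across $\partial D$. By Theorem 3.1(i), the final string link is trivial in $\mathcal H$.

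Let $S$ be $\{0,a\}$ for a vertex $a$, or $\{0,a,b\}$ for an edge $ab$. Then $S\cup\{\infty\}$ contains no heavy pair. So only the five distinguished moves affect $\lambda^\infty_S$. By Lemma 3.4(i), each multiplies it by an element $gx_0^{-q}g^{-1}$.

Apply the Magnus expansion $x_i\mapsto1+t_i$. Here the $t_i$ do not commute, and monomials with a repeated index are set to zero. On the normal closure of $x_0$, the non-constant coefficients are additive, since every non-constant term contains $t_0$.

If $g$ has exponent sums $\alpha$ and $\beta$ in $x_a$ and $x_b$, then the coefficients of
$$t_at_0,\qquad t_bt_0,\qquad t_at_0t_b$$
in $gx_0^{-q}g^{-1}$ are $-q\alpha$, $-q\beta$ and $q\alpha\beta$. In $\lambda^\infty_S(T)$, which is the image of $w^q$, they are $q\sigma_a$, $q\sigma_b$ and $-q\gamma_{ab}$.

For each vertex $i$, let $-qv_i(s)$ be the change that the $s$th distinguished move makes to the coefficient of $t_it_0$. This defines an integer $v_i(s)$. By Theorem 3.1(iii), it does not depend on which set $S$ is used. At the end, all non-constant coefficients vanish. Therefore $\sum_sv_i(s)=\sigma_i$ and $\sum_sv_a(s)v_b(s)=\gamma_{ab}$. This is $(*)$, so $c\in\mathcal D$. $\square$

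## 5. BEHAVIOUR OF COHOMOLOGY UNDER SURGERY

From now on, manifolds are smooth, compact and oriented. Unless we say otherwise, 3-manifolds are closed and connected. The *triple form* of $M$ is
$$\mu_M(a,b,f)=\langle a\cup b\cup f,[M]\rangle\qquad(a,b,f\in H^1(M;\mathbb Z)).$$
We will often use the following observation. A class that vanishes on each component of a link is represented by a closed form that vanishes near the link. Such a form extends by zero over any surgery along the link.

Suppose that $\mu_M(a,b,\cdot)=0$. By Poincaré duality, $a\cup b$ is then zero in real cohomology. Choose closed forms $\alpha$ and $\beta$ representing $a$ and $b$, and a form $\gamma$ with $d\gamma=\alpha\wedge\beta$. Define
$$\kappa_M(a,b)=\int_M\gamma\wedge d\gamma.$$
This is a version of the Sato–Levine invariant [19].

Adding a closed form to $\gamma$ does not change the integral. If $\alpha$ is replaced by $\alpha+dh$, we may replace $\gamma$ by $\gamma+h\beta$. The integral is again unchanged, by Stokes' theorem and the identity $\beta\wedge\beta=0$. The same applies to $\beta$. So $\kappa_M$ is well defined.

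Clearly $\kappa_M(-a,-b)=\kappa_M(a,b)$ and $\kappa_{-M}=-\kappa_M$. Also, $\kappa$ is additive under connected sum, because all three forms can be chosen to vanish on a ball.

**Lemma 5.1.** *Let $M$ be obtained from $P$ by integral surgery along a link whose components are linearly independent in $H_1(P;\mathbb Q)$. Then $H^1(M;\mathbb Z)$ is identified with the group of classes in $H^1(P;\mathbb Z)$ that vanish on every component, and $\mu_M$ is the restriction of $\mu_P$. If two such classes satisfy $\mu_P(a,b,\cdot)=0$, then $\kappa_M(a,b)=\kappa_P(a,b)$.*

*Proof.* By duality, the meridians are rationally trivial in the link exterior $X$. So $H^1(X;\mathbb Z)=H^1(P;\mathbb Z)$. The classes that extend to $M$ are those that vanish on the framing curves, and hence on the components. The observation above shows that the triple forms agree.

For the last assertion, choose $\alpha$ and $\beta$ to vanish near the link. Then $\gamma$ is closed there. The components are independent, so we may add a closed form to $\gamma$ to make its periods on them zero. After adding an exact form, $\gamma$ also vanishes near the link. Now extend all three forms by zero to $M$. $\square$

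**Lemma 5.2.** *Let $M$ be obtained from $N$ by Dehn surgery along a link.*

*(i) If the components are null-homologous, there is a homomorphism $H^1(N;\mathbb Z)\to H^1(M;\mathbb Z)$ that preserves triple forms.*

*(ii) If they are null-homotopic and $N$ is aspherical, there is a degree one map $M\to N$.*

*Proof.* Part (i) follows from the observation above. Part (ii) is as in [2]. The boundary tori of the link exterior have trivial image in $\pi_1(N)$. So the inclusion of the exterior into $N$ extends over the new solid tori.

The degree of this extension differs from one by the degrees of the maps on the closed manifolds formed from each new solid torus and the corresponding old one. These maps lift to the contractible universal cover of $N$, and so have degree zero. $\square$

## 6. FROM COBORDISMS TO SURGERY CURVES

The *size* of a 4-dimensional cobordism is the least number of handles needed to build it from a collar on its incoming boundary. Size is subadditive under composition and is unchanged by reversal. The following handle trading argument is standard (compare [5] and [9]). What matters here is that it does not increase the number of handles.

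**Proposition 6.1.** *Let $W$ be a connected cobordism from $N$ to $M$ of size at most $k$. Let $f$ be a map from $W$ to an aspherical complex $B$, whose restrictions to $N$ and $M$ are $\pi_1$-surjective. Then $M$ is obtained from $N$ by integral surgery along a link with at most $k$ components, each of which is mapped by $f$ to a null-homotopic loop.*

*Proof.* Cancel the 0-handles and 4-handles. Close up the cores of the 1-handles by disjoint arcs in $N$. Since $\pi_1(N)\to\pi_1(B)$ is onto, we may choose these arcs so that the resulting loops are null-homotopic in $B$.

After sliding one foot of each 1-handle along its arc, the handle becomes a boundary summand $S^1\times D^3$ whose core is the chosen loop. Replace this summand by $D^2\times S^2$. This does not alter the boundary. It exchanges the 1-handle for a 2-handle, and $f$ extends over the new piece because $B$ is aspherical.

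Treat the 3-handles in the same way, working from $M$. The new cobordism is the trace of a framed link in $N$ with at most $k$ components. Since $f|_N$ extends over it, each component is null-homotopic in $B$. $\square$

The usual way to unknot a surgery curve adds a new component for each crossing change. We need a uniform bound, and we obtain one from a theta-curve with two trivial constituents (compare [11]).

**Lemma 6.2.** *Integral surgery along a link with $k$ null-homotopic components can be replaced by integral surgery along a link of $3k$ unknots.*

*Proof.* Let $K$ be a component. It can be made into an unknot by crossing changes in small balls that miss the other components. Write $K=K_1\cup K_2$, where $K_2$ is a short arc outside these balls. Let $\delta$ be a parallel copy of $K_1$ with the same endpoints. Then $K_1\cup\delta$ bounds a long thin band.

Direct the band from one end to the other. In each ball, an earlier stretch of the band crosses a later one. Push the $\delta$ edge of the earlier stretch through both edges of the later stretch.

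This changes the crossing of $\delta$ with itself, and so $\delta\cup K_2$ is now an unknot. The curve $K_1\cup\delta$ is still an unknot. For, its band has only ribbon singularities, in each of which a later stretch passes through an earlier one. The band can therefore be retracted from its far end.

Let $U_1=K_1\cup\delta$ and $U_2=K_2\cup\delta'$, made disjoint by using a parallel copy $\delta'$ of $\delta$. Let $U_3$ be a small 0-framed circle around $\delta$ and $\delta'$.

Slide $U_1$ over $U_2$, cancelling the two parallel arcs. Then $U_3$ is a 0-framed meridian of $U_2$, so these two components can be deleted without changing the surgered manifold. The curve that remains is $K$. We choose the framing of $U_1$ so that $K$ receives its original framing. Repeat this for each component. $\square$

## 7. SURGERY ALONG UNKNOTS

In this section, $N$ is the Heisenberg manifold. It is aspherical, and $\pi=\pi_1(N)$ is the free nilpotent group of class two on generators $\xi$ and $\eta$.

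Let $\alpha$ and $\beta$ be the closed forms dual to $\xi$ and $\eta$ that are pulled back from the torus. A connection form $\gamma$ satisfies $d\gamma=\alpha\wedge\beta$. We orient $N$ so that $\int_N\gamma\wedge d\gamma=1$. The triple form of $N$ is zero, and
$$\kappa_N(a,b)=\big(a(\xi)b(\eta)-a(\eta)b(\xi)\big)^2.$$
Pulling back the three forms shows that any map $f\colon M\to N$ has degree $\kappa_M(f^*[\alpha],f^*[\beta])$.

We now construct the examples. With the notation of Lemma 2.2, define the words
$$\rho_j=\prod_{i<l}[x_i,x_l]^{m_{jil}}.$$
Form a pure braid with strands $x_1,\dots,x_r,y_1,\dots,y_s$, in which the strands $y_j$ take turns to trace out the words $\rho_j$ while the others stay still. Let $Q$ be the result of 0-surgery along its closure. We use the same letters for the meridians.

All linking numbers vanish, so the meridians form a basis for $H_1(Q)$. The triple form of such a manifold is given by the triple linking numbers [22]; compare [21]. Thus, up to an overall sign,
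$$\mu_Q=\sum_j\sum_{i<l}m_{jil}\;y_j\wedge x_i\wedge x_l\in\Lambda^3H_1(Q).\tag{1}$$
The components $x_i$ form an unlink. Regard them as 1-handles, and regard the components $y_j$ as 2-handles. This gives a 4-manifold $V$ with $\partial V=Q$ and
$$\pi_1(V)=\langle x_1,\dots,x_r\mid\rho_1,\dots,\rho_s\rangle.$$
Choose based meridians in $Q$ so that $x_i$ maps to the generator $x_i$ of this group. Each meridian $y_j$ is trivial in $V$.

Let $P=N\,\#\,Q\,\#\,(-Q)$, and use primes for elements of the last summand. Choose a framed link in $P$ whose components represent
$$x_ix'_i\ \ (1\le i\le r),\qquad y_jy'_j\ \ (1\le j\le s),\qquad x_1\xi^{-1},\qquad x_2\eta^{-1}.\tag{2}$$
Let $M_c$ be the result of surgery along this link. The two copies of $Q$ have been matched with opposite signs. As we will see, this makes their triple forms add and their invariants $\kappa$ cancel.

Theorems 1.3 and 1.4 follow from the next proposition.

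**Proposition 7.1.** *The following are equivalent.*

*(i) $c\in\mathcal D$.*

*(ii) $M_c$ is obtained from $N$ by integral surgery along a link of at most $9r+9s+6$ unknots.*

*(iii) $M_c$ is homeomorphic to the result of some Dehn surgery along a link in $N$ with null-homotopic components.*

*(iv) There is a map $M_c\to N$ of degree $\pm1$.*

*When they hold, there is a map of degree $+1$.*

*Proof.* Suppose that (i) holds. Take the boundary connected sum of $N\times[0,1]$ with $V$ and $-V$, along $N\times\{1\}$. Attach 2-handles along the link (2). The result is a cobordism $W$ from $N$ to $M_c$ of size at most $3r+3s+2$.

Let $(v_i)$ be as in Lemma 2.2(i). Choose $g_i\in\pi$ with image $v_i$ in $H_1(N)=\mathbb Z^2$, taking $g_1=\xi$ and $g_2=\eta$. In $\pi$ we have
$$[g_i,g_l]=[g_i^{-1},g_l^{-1}]=[\xi,\eta]^{\det(v_i,v_l)}.$$
So the assignments $x_i\mapsto g_i$ and $x'_i\mapsto g_i^{-1}$ respect the relations of both copies of $V$. Together with the identity on $\pi$, they kill all the curves (2). Since $N$ is aspherical, they define a retraction $W\to N$.

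Its restriction to $M_c$ has degree one, because $M_c$ and $N$ are homologous in $W$. In particular, this restriction is $\pi_1$-surjective. Proposition 6.1 and Lemma 6.2 now give (ii).

Clearly (ii) implies (iii). By Lemma 5.2(ii), (iii) implies (iv).

Finally, suppose that (iv) holds. The curves (2) are independent in homology. So Lemma 5.1 identifies $H^1(M_c;\mathbb Z)$ with $H^1(Q;\mathbb Z)$. A class $a$ on $Q$ corresponds to the class on $P$ that is $a$ on $Q$, is $-a$ on $-Q$, and takes the values $a(x_1)$ and $a(x_2)$ on $\xi$ and $\eta$. Hence $\mu_{M_c}=2\mu_Q$.

Let $a$ and $b$ be the pull-backs of $[\alpha]$ and $[\beta]$ under the given map, and put $v_i=(a(x_i),b(x_i))$. The product $a\cup b$ is zero in real cohomology, so $\mu_Q(a,b,\cdot)=0$. Evaluate this on the class dual to $y_j$. By (1), we obtain $\omega_j(v_1,\dots,v_r)=0$.

Moreover, the corresponding classes on $P$ satisfy $\mu_P(a,b,\cdot)=0$, since this holds on each summand. By Lemma 5.1,
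$$\pm1=\kappa_{M_c}(a,b)=\det(v_1,v_2)^2+\kappa_Q(a,b)-\kappa_Q(-a,-b)=\det(v_1,v_2)^2.$$
Lemma 2.2(ii) now gives (i). $\square$

## 8. SURGERY ALONG NULL-HOMOLOGOUS CURVES

For Theorem 1.5, the relevant target is a torus $T^b$. We must realise identities in $H_3(T^b)=\Lambda^3\mathbb Z^b$ by cobordisms whose size does not depend on the coefficients. A cobordism *over* $T^b$ is one over which the given maps to $T^b$ extend.

**Lemma 8.1.** *For all $b$ and $t$, there is a constant $C(b,t)$ with the following property. Take two disjoint unions of at most $t$ three-tori, each with a map to $T^b$. If they represent the same class in $H_3(T^b)$, then there is a cobordism between them over $T^b$ of size at most $C(b,t)$.*

*Proof.* Every map between tori is homotopic to a linear one. Write $[u,v,w]$ for $T^3$, equipped with the linear map that sends the three coordinate circles to $u,v,w\in\mathbb Z^b$. Each of the following moves is realised by a cobordism over $T^b$ of universally bounded size.

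(a) $[u,v,w]\sim[v,w,u]\sim[v,u,-w]$, and $[u,u,w]\sim[0,u,w]$.

(b) $[u+u',v,w]\sim[u,v,w]\sqcup[u',v,w]$, and $[0,v,w]\sim\emptyset$.

(c) $[mu,v,w]\sim[u,mv,w]$ for every integer $m$.

The moves (a) are orientation-preserving changes of coordinates. For (b), use the product of $T^2$ with a pair of pants or a disc.

For (c), the case $m=0$ follows from (a) and (b). Changing the signs of the first two coordinates reduces the remaining cases to $m>0$. Let $C_m$ be the exterior of the $(m,1)$-cable in a solid torus. Its first homology is freely generated by the outer longitude and the inner meridian. Map these to $u$ and $v$ respectively.

The outer longitude and meridian are then sent to $u$ and $mv$. A suitable inner longitude and the inner meridian are sent to $mu$ and $v$. So $C_m\times S^1$ is the required cobordism. Now $C_m$ is a Dehn filling of a fixed manifold, namely the product of a pair of pants and a circle. A filling adds only two handles. Hence the size of $C_m\times S^1$ is bounded independently of $m$.

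Let $\epsilon_1,\dots,\epsilon_b$ be the standard basis. Using (a) and (b), expand each torus into $b^3$ tori whose entries are multiples of basis vectors. Using (c), collect the three coefficients of each into one entry. Discard the tori with a repeated basis vector. Reorder the entries of the others, and combine them to obtain
$$\bigsqcup_{i<j<l}[m_{ijl}\epsilon_i,\epsilon_j,\epsilon_l].$$
The number of moves is bounded in terms of $b$ and $t$. The integers $m_{ijl}$ are the coordinates of the homology class. So both unions reach the same result. $\square$

Take $d$, $e$ and $A_c(y)$ from Lemma 2.3. Put $g=(e+1)d$. Let $B(y)$ be the $g\times g$ block diagonal matrix formed from $e+1$ copies of $A_c(y)$. Let
$$H=Y\oplus U\oplus U',\qquad Y=\mathbb Z^e,\quad U=U'=\mathbb Z^g.$$
Define an alternating trilinear form on $H$ by $\mu(y,u,u')=u^TB(y)u'$, with $\mu$ vanishing whenever two arguments lie in the same summand.

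We construct a manifold $M'_c$ with this triple form. Let $T_H$ be the torus with first cohomology $H$, and regard $\mu$ as a class in $H_3(T_H)$. It is represented by $eg^2$ linear three-tori, one for each coefficient of $B$. Add a torus $[\epsilon,0,0]$ for each basis vector $\epsilon$ of $H_1(T_H)$. Let $P$ be the connected sum of all these tori.

The map $H_1(P)\to H_1(T_H)$ is onto. Let $M'_c$ be the result of integral surgery along a link representing a basis for its kernel. By Lemma 5.1, $H^1(M'_c;\mathbb Z)=H$, and the triple form is $\mu$.

The map to $T_H$ extends over the trace of this surgery, and its restriction to $M'_c$ is $\pi_1$-surjective. Thus $M'_c$ is cobordant over $T_H$ to a disjoint union of three-tori. Both the number of tori and the size of the cobordism are bounded independently of $c$.

Theorem 1.5 follows from the next proposition.

**Proposition 8.2.** *Let $N$ have the integral cohomology ring of $\Sigma_g\times S^1$. There is an integer $k$, independent of $c$, such that the following are equivalent.*

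*(i) $c\in\mathcal D$.*

*(ii) $M'_c$ is obtained from $N$ by integral surgery along a link with at most $k$ components, each null-homologous.*

*(iii) $M'_c$ is homeomorphic to the result of some Dehn surgery along a link in $N$ with null-homologous components.*

*Proof.* Choose a basis $z,a_1,b_1,\dots,a_g,b_g$ for $H^1(N;\mathbb Z)$ in which the only non-zero triple products, up to permutation, are $\mu_N(z,a_i,b_i)=1$. This basis defines a map $N\to T^{2g+1}$ that is an isomorphism on $H_1$.

In dimension three, oriented bordism agrees with homology. So $N$ is cobordant over $T^{2g+1}$ to a union of $g$ three-tori. Fix one such cobordism.

Suppose that (i) holds, and choose $y$ with $\det B(y)=\pm1$. Then $y$ is primitive. Define $\theta\colon H^1(N;\mathbb Z)\to H$ by
$$\theta(z)=y,\qquad\theta(a_i)=\epsilon_i\in U,\qquad\theta(b_i)=B(y)^{-1}\epsilon_i\in U'.$$
This is a split injection that preserves triple forms. It induces a map $T_H\to T^{2g+1}$. The composite map from $M'_c$ is $\pi_1$-surjective, and it represents the same homology class as the map from $N$.

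Join the two unions of three-tori using Lemma 8.1. We obtain a cobordism from $N$ to $M'_c$ over $T^{2g+1}$, whose size is at most a constant $k$ independent of $c$ and $y$. The two ends lie in the same component, since their homology class is non-zero. Discard the other components and apply Proposition 6.1. The components of the resulting link are null-homotopic in $T^{2g+1}$, and hence null-homologous in $N$. This is (ii).

Clearly (ii) implies (iii). Suppose that (iii) holds. Lemma 5.2(i) gives a homomorphism $\theta\colon H^1(N;\mathbb Z)\to H$ that preserves triple forms up to sign. The bilinear form $\mu(\theta(z),\cdot,\cdot)$ pulls back to a unimodular form on the span of the $a_i$ and $b_i$. So it has rank at least $2g$ modulo every prime.

Let $y$ be the component of $\theta(z)$ in $Y$. Suppose that a prime $p$ divides $\det A_c(y)$. Then $B(y)$ has rank at most $g-e-1$ modulo $p$. So the restriction of our bilinear form to $U\oplus U'$ has rank at most $2(g-e-1)$.

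Including $Y$ adds $e$ rows and $e$ columns. The total rank is therefore at most $2g-2$, which is a contradiction. Hence $\det A_c(y)=\pm1$, and $c\in\mathcal D$. $\square$

*Proof of Corollary 1.6.* Suppose that there is such an algorithm. Apply it to $M_c$ or $M'_c$, as appropriate. For each framed link in the list, test whether surgery gives $N$, using [13]. If it does, test whether the cores of the new solid tori are null-homotopic or null-homologous, respectively. The first of these tests is a word problem in a finitely presented nilpotent group, and so is soluble.

By Propositions 7.1 and 8.2, some link passes both tests exactly when $c\in\mathcal D$. This is impossible, since $\mathcal D$ is not recursive. $\square$

## 9. THE ROLE OF THE HYPOTHESES

We first show that Theorem 1.1 requires more than one operation.

**Proposition 9.1.** *For each $q$, there is an algorithm to decide whether $h_q(L)\le1$.*

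*Proof.* Cut $L$ open to form a string link $T$. By Theorem 3.1 and Lemma 3.4, $h_q(L)\le1$ exactly when either $T$ is trivial in $\mathcal H$, or $T$ lies in some $R_j$ and is conjugate there to some $x_i^{\pm q}$. The class of $T$ in $\mathcal H$ can be computed [10]. The conjugacy problem in a finitely generated nilpotent group is soluble [1]. $\square$

The conditions on the surgery curves are also essential to our argument.

**Proposition 9.2.** *For every $c$, the manifold $M_c$ is obtained from the Heisenberg manifold by integral surgery along some link with at most $3r+3s+2$ components.*

*Proof.* The cobordism $W$ in Proposition 7.1 exists for every $c$. Only the retraction depends on a solution. Apply Proposition 6.1 with $B$ a point. $\square$

Thus a short surgery description of $M_c$ is always available. What cannot be decided is whether there is one that uses only null-homotopic curves. In $S^3$ this condition is automatic, so a different idea would be needed to show that the Dehn surgery number is not computable.
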